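\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\fac}{fac}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\mathbf{r}}
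\newcommand{\bi}{\mathbf{i}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tth}{\tilde{\theta}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title{Enveloping algebras arising from locally free modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a symmetrizable generalized Cartan matrix with symmetrizer $D$, and
$\n$ the positive part of its Kac--Moody Lie algebra. Denote by $H$ and $\Pi$
the generalized path algebra and the generalized preprojective algebra of Geiss,
Leclerc and Schr\"oer. We settle two conjectures of these authors. By lifting
Hall numbers to a graded covering, we prove that the convolution algebra of $H$
is always isomorphic to $U(\n)$. We then show that the support conjecture, on
which their construction of semicanonical bases from $\Pi$ depends, is false in
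type $\mathbb{F}_4$. Finally, we prove that in each degree the support
conjecture becomes true once $D$ is replaced by a sufficiently large multiple.
This yields a semicanonical basis of $U(\n)$ in every symmetrizable type, which
is Lusztig's basis when $C$ is symmetric.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Ringel \cite{R} obtained the enveloping algebra $U(\n)$ in Dynkin type by
counting submodules over $\mathbb{F}_q$ and then putting $q=1$. Over $\C$, the
role of the value at $q=1$ is played by the Euler characteristic. In this way
Schofield \cite{S} and Lusztig \cite{L91} realized $U(\n)$, for every symmetric
Kac--Moody Lie algebra, by constructible functions on representations of a
quiver. Lusztig \cite{L91,L00} gave a second realization using the preprojective
algebra. It leads to the semicanonical basis, which is indexed by the irreducible
components of the nilpotent varieties.

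Non-symmetric Cartan matrices are traditionally treated with species. These
require field extensions, so they are not available over $\C$. Geiss, Leclerc and
Schr\"oer \cite{GLS1} replaced the field extensions by truncated polynomial
rings. To a symmetrizable generalized Cartan matrix $C$, a symmetrizer $D$ and an
orientation $\Omega$, they attached algebras $H=H(C,D,\Omega)$ and
$\Pi=\Pi(C,D)$. In \cite{GLS3} they constructed an epimorphism $\eta_H$ from
$U(\n)$ onto a convolution algebra $\cM(H)$ of functions on locally free
$H$-modules.

\begin{conjecture*}[I, \cite{GLS3}]
The map $\eta_H:U(\n)\to\cM(H)$ is always an isomorphism.
\end{conjecture*}

For path algebras this is the theorem of Schofield and Lusztig. It was proved for
Dynkin type in \cite{GLS3}, and for type $\widetilde{\mathbb{C}}_n$ with the
minimal symmetrizer by Castillo G\'omez and Geiss \cite{CG}. The last two proofs
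use detailed information on indecomposable modules.

In \cite{GLS4}, Geiss, Leclerc and Schr\"oer showed that the components of
maximal dimension of the nilpotent varieties of $\Pi$ form the crystal of
$U(\n)$. However, the generators of the convolution algebra
$\widetilde{\cM}(\Pi)$ need not satisfy the Serre relations. Let $\mathcal{I}$ be
the ideal generated by the Serre elements.

\begin{conjecture*}[II, the support conjecture, \cite{GLS4}]
Every function in $\mathcal{I}$ vanishes generically on every maximal component.
\end{conjecture*}

Assuming this, they proved that $\widetilde{\cM}(\Pi)/\mathcal{I}\cong U(\n)$ and
obtained a semicanonical basis. To our knowledge, both conjectures have remained
open.

Our starting point is the work of Ruan, Sheng and Zhang \cite{RSZ} on 1-cyclic
complexes of projective representations of a Dynkin quiver $Q$. Such complexes
are modules over $kQ\otimes k[\eps]/(\eps^2)$, which is the algebra $H$ with
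$D=\diag(2,\dots,2)$. They lift the objects to the $\Z$-graded covering, choosing
the degrees of the summands so that the count can be carried out upstairs, and
then pass to $q=1$ to obtain Lie algebras. We apply this idea to an arbitrary
$H$. For a suitable choice of degrees, the covering becomes the category of
representations of an ordinary quiver.

\subsection{Main results}
The covering gives a short proof of Conjecture I.

\begin{theorem*}[A]
For all $C$, $D$ and $\Omega$, the map $\eta_H:U(\n)\to\cM(H)$ is an isomorphism.
Moreover, $\widetilde{\cM}(\Pi)/\mathcal{I}\cong U(\n)$.
\end{theorem*}

Thus one consequence of Conjecture II holds unconditionally. The conjecture
itself does not hold, even in Dynkin type.

\begin{theorem*}[B]
Let $C$ be of type $\mathbb{F}_4$ and $D=\diag(2,2,1,1)$. There is a function in
$\mathcal{I}$ whose generic value on a maximal component of rank vector
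$(2,3,4,2)$ is $-4$.
\end{theorem*}

The failure is caused by a product of two nonzero elements which vanishes in the
truncated polynomial ring. This suggests truncating at a higher order, that is,
replacing $D$ by $nD$. For a maximal component $Z$, write $\rho_Z(f)$ for the
generic value of $f$ on $Z$.

\begin{theorem*}[C]
Let $C$ be symmetrizable with symmetrizer $D$. For each rank vector $\br$ there
is an integer $n_0$ such that the following hold for all $n\geq n_0$.

(1) The support conjecture for $\Pi(C,nD)$ is true in degree $\br$.

(2) The forms $\rho_Z$, for $Z$ a maximal component of rank vector $\br$ for
$\Pi(C,nD)$, are a basis of $U(\n)_{\br}^*$. This basis does not depend on $n$.

\noindent The dual bases together form a basis $\mathcal{S}$ of $U(\n)$, and each
left ideal $U(\n)e_i^p$ is spanned by a subset of $\mathcal{S}$.
\end{theorem*}

We call $\mathcal{S}$ the \emph{semicanonical basis}. The name is justified by
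our last result.

\begin{theorem*}[D]
If $C$ is symmetric and $D$ is the identity matrix, one can take $n_0=1$ for all
$\br$. In particular, $\mathcal{S}$ is Lusztig's semicanonical basis.
\end{theorem*}

Section 2 collects the definitions and the results that we quote. In Section 3 we
compute Hall numbers on the covering, and in Section 4 we deduce Theorem A.
Theorem B is proved in Section 5 by a direct calculation. In Section 6 we reduce
Theorem C to a claim about lattices over $\C[[t]]$. The claim and Theorem D are
proved in Section 7, with the help of the motivic Serre invariant.

\subsection{Notations}
Throughout, $C=(c_{ij})_{i,j\in I}$ is a generalized Cartan matrix, and
$D=\diag(c_i)$ has positive integer entries with $DC$ symmetric. The derived
Kac--Moody Lie algebra $\mathfrak{g}'(C)$ has Chevalley generators $e_i,f_i,h_i$
with $[h_i,e_j]=c_{ij}e_j$, and $\n=\n(C)$ is generated by the $e_i$. By the
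Gabber--Kac theorem \cite[Th. 9.11]{K}, $U(\n)$ is defined by the Serre relations
$(\ad e_i)^{1-c_{ij}}(e_j)=0$, $i\neq j$. It is graded by $\mathbb{N}^I$, with
$e_i$ of degree $\alpha_i$, the $i$-th unit vector. For a word
$\bi=(i_1,\dots,i_l)$ in $I$ we write $e_{\bi}=e_{i_1}\cdots e_{i_l}$, and
similarly for other generators.

We denote by $\chi$ the Euler characteristic of a complex constructible set. We
use its additivity, its Fubini formula, and the fact that a set with an algebraic
$\C^*$-action has the same Euler characteristic as its fixed locus \cite{BB}.

\section{Categories of locally free modules}

This section recalls the constructions of \cite{GLS1,GLS3,GLS4}. For $c_{ij}<0$
put
$$g_{ij}=\gcd(|c_{ij}|,|c_{ji}|),\qquad f_{ij}=|c_{ij}|/g_{ij},\qquad
k_{ij}=\gcd(c_i,c_j).$$
Then $c_i=k_{ij}f_{ji}$. An orientation $\Omega$ contains exactly one of $(i,j)$
and $(j,i)$ whenever $c_{ij}<0$, and has no oriented cycles. Put $\sgn(i,j)=1$ if
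$(i,j)\in\Omega$, and $\sgn(i,j)=-1$ if $(j,i)\in\Omega$.

Consider the quiver with vertex set $I$, a loop $\eps_i$ at each vertex, and
arrows $a_{ij}^{(g)}:j\to i$ for $c_{ij}<0$ and $1\leq g\leq g_{ij}$. The algebra
$\Pi=\Pi(C,D)$ is its complex path algebra modulo the relations
\begin{gather}
\eps_i^{c_i}=0,\label{r1}\\
\eps_i^{f_{ji}}a_{ij}^{(g)}=a_{ij}^{(g)}\eps_j^{f_{ij}},\label{r2}\\
\sum_{j,g}\ \sum_{f=0}^{f_{ji}-1}\sgn(i,j)\,
\eps_i^{f}a_{ij}^{(g)}a_{ji}^{(g)}\eps_i^{f_{ji}-1-f}=0.\label{r3}
\end{gather}
The algebra $H$ is the quotient of $\Pi$ by the arrows $a_{ij}^{(g)}$ with
$(i,j)\notin\Omega$.

Put $H_i=\C[\eps_i]/(\eps_i^{c_i})$. A finite dimensional module
$M=\bigoplus_iM_i$ is \emph{locally free} of \emph{rank vector} $\br=(r_i)$ if
$M_i\cong H_i^{r_i}$ for all $i$. Let $E_i$ be the locally free module of rank
vector $\alpha_i$. For a word $\bi=(i_1,\dots,i_l)$, let $\Fl_{\bi}(M)$ be the
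variety of flags of submodules
$$0=M^0\subset M^1\subset\cdots\subset M^l=M,\qquad M^k/M^{k-1}\cong E_{i_k}.$$
All terms of such a flag are locally free. We regard the integers
$\chi(\Fl_{\bi}(M))$ as Hall numbers at $q=1$.

The convolution of constructible functions is
$(ff')(M)=\int_{U\subseteq M}f(U)f'(M/U)\,d\chi$. Let $\theta_i$ (resp. $\tth_i$)
be the characteristic function of $E_i$ on $H$-modules (resp. $\Pi$-modules).
These functions generate the algebra $\cM(H)$ (resp. $\widetilde{\cM}(\Pi)$). The
value of $\theta_{\bi}$ or $\tth_{\bi}$ at $M$ is $\chi(\Fl_{\bi}(M))$. The ideal
$\mathcal{I}$ is generated by the functions $(\ad\tth_i)^{1-c_{ij}}(\tth_j)$,
$i\neq j$.

\begin{theorem}\label{known1}
(1) {\rm(\cite{GLS3})} There is an epimorphism of algebras
$\eta_H:U(\n)\to\cM(H)$ with $e_i\mapsto\theta_i$.

(2) {\rm(\cite{S}, \cite[Sect. 10]{L91})} If $D$ is the identity matrix, so that
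$H$ is the path algebra of an acyclic quiver, then $\eta_H$ is an isomorphism.
\end{theorem}

Let $\Pi(\br)$ be the constructible set of those $\Pi$-module structures on
$\bigoplus_iH_i^{r_i}$ which admit a flag of some type $\bi$. Here the action of
the $\eps_i$ is fixed. In \cite{GLS4} it varies in its orbit, which changes
neither the set of components nor the generic values. Put
$$d(\br)=\sum_{(i,j)\in\Omega}c_i|c_{ij}|r_ir_j,$$
the dimension of the space of $H$-module structures. Denote by $\fac_iM$ the
largest quotient of $M$ supported at the vertex $i$.

\begin{definition}
Let $\bs=((i_1,p_1),\dots,(i_l,p_l))$ with $i_k\in I$ and $p_k\geq1$. A
\emph{regular filtration of type $\bs$} of $M$ is a chain of submodules
$0=M^0\subset\cdots\subset M^l=M$ with $M^k/M^{k-1}\cong E_{i_k}^{p_k}$ and
$\fac_{i_k}M^{k-1}=0$ for all $k$.
\end{definition}

The crystal modules of \cite{GLS4} have regular filtrations. Indeed, if $M$ is a
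crystal module, then by definition $\fac_iM$ is locally free and the kernel of
$M\to\fac_iM$ is again a crystal module.

\begin{theorem}[\cite{GLS4}]\label{known2}
(1) Every irreducible component of $\Pi(\br)$ has dimension at most $d(\br)$. The
components of dimension $d(\br)$ are called maximal, and their set is denoted by
$\cB(\br)$.

(2) A generic module $M$ in $Z\in\cB(\br)$ is a crystal module. In particular, it
has a regular filtration, and $\fac_iM\cong E_i^{\varphi_i(Z)}$ for an integer
$\varphi_i(Z)$.

(3) The maximal components form the crystal of $U(\n)$, with string functions
$\varphi_i$. In particular, for every $p\geq0$,
$$|\{Z\in\cB(\br)\mid\varphi_i(Z)\geq p\}|=\dim U(\n)_{\br-p\alpha_i}.$$

(4) The linear forms $\rho_Z$, $Z\in\cB(\br)$, on $\widetilde{\cM}(\Pi)$ are
linearly independent.
\end{theorem}

\section{Hall numbers for locally free modules}

In this section we express the Hall numbers of certain $H$-modules as sums of
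Hall numbers of a quiver. Let $c$ be the least common multiple of the $c_i$, and
put
$$d_i=c/c_i,\qquad d_{ij}=c/k_{ij}=d_if_{ji}=d_jf_{ij}.$$
The relations of $H$ are homogeneous for $\deg\eps_i=d_i$ and
$\deg a_{ij}^{(g)}=0$. We shall use the graded locally free modules concentrated
in the degrees $0,1,\dots,c-1$.

\begin{definition}
The \emph{unfolded quiver} $Q^u$ has the vertices $(i,b)$ with $i\in I$ and
$b\in\Z/d_i\Z$. For $(i,j)\in\Omega$, $1\leq g\leq g_{ij}$ and
$b\in\Z/d_{ij}\Z$, it has an arrow
$$a_{ij}^{(g,b)}:(j,\,b\bmod d_j)\longrightarrow(i,\,b\bmod d_i).$$
\end{definition}

This is a quiver of the kind used for folding in \cite[Ch. 14]{L93}. It is
acyclic, and has no arrows between vertices with the same first entry. A vertex
$(j,b')$ is joined to the vertices $(i,b)$, $b\in\Z/d_i\Z$, by
$g_{ij}d_{ij}/d_j=|c_{ij}|$ arrows in total. Hence the symmetric Cartan matrix
$C^u$ of $Q^u$ satisfies
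\begin{equation}\label{fold}
\sum_{b\in\Z/d_i\Z}c^u_{(i,b),(j,b')}=c_{ij}\qquad\text{for all }i,j,b'.
\end{equation}

For a representation $V$ of $Q^u$, define a graded $H$-module $\Phi(V)$ by
$$\Phi(V)_i=\bigoplus_{m=0}^{c-1}V_{(i,m)}\,z^m.$$
Here $z$ records the degree, and $z^m=0$ for $m\geq c$. The loop $\eps_i$ acts as
multiplication by $z^{d_i}$, and $a_{ij}^{(g)}$ acts in degree $m$ as
$a_{ij}^{(g,m)}$. Relation \eqref{r1} is clear. Relation \eqref{r2} holds because
$\eps_i^{f_{ji}}$ and $\eps_j^{f_{ij}}$ both act as $z^{d_{ij}}$, while
$a_{ij}^{(g,m)}$ depends only on $m$ modulo $d_{ij}$. The functor $\Phi$ is
exact, and $\Phi(V)_i$ is free over $H_i$ of rank $\sum_b\dim V_{(i,b)}$.

\begin{lemma}\label{lift}
The map $W\mapsto\Phi(W)$ is a bijection from the subrepresentations of $V$ to
the graded locally free submodules of $\Phi(V)$.
\end{lemma}

\begin{proof}
It is clearly injective. Let $U\subseteq\Phi(V)$ be graded and locally free. Then
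$U_i$ has an $H_i$-basis of homogeneous elements. A basis element $x$ satisfies
$\eps_i^{c_i-1}x\neq0$. Thus $\deg x+(c_i-1)d_i<c$, that is, $\deg x<d_i$.

For $0\leq b<d_i$, write the degree $b$ part of $U_i$ as $W_{(i,b)}z^b$. Since
$U_i$ is generated in these degrees, its degree $m$ part is $W_{(i,m)}z^m$ for
every $0\leq m<c$. Finally, $U$ is stable under $a_{ij}^{(g)}$ if and only if $W$
is stable under all $a_{ij}^{(g,b)}$.
\end{proof}

\begin{proposition}\label{hall}
For every representation $V$ of $Q^u$ and every word $\bi=(i_1,\dots,i_l)$,
$$\chi(\Fl_{\bi}(\Phi(V)))=
\sum_{b_1,\dots,b_l}\chi\bigl(\Fl_{((i_1,b_1),\dots,(i_l,b_l))}(V)\bigr),$$
where $b_k$ runs through $\Z/d_{i_k}\Z$.
\end{proposition}

\begin{proof}
Let $\lambda\in\C^*$ act on the degree $m$ part of $\Phi(V)$ by $\lambda^m$. This
action commutes with the arrows $a_{ij}^{(g)}$ and rescales the loops. So it
induces an action on $\Fl_{\bi}(\Phi(V))$, whose fixed points are the graded
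flags. By Lemma \ref{lift}, these are the images of the chains $(W^k)$ of
subrepresentations of $V$ with $\Phi(W^k/W^{k-1})\cong E_{i_k}$. By comparing
ranks, this condition says that $W^k/W^{k-1}$ is simple at some vertex
$(i_k,b_k)$. Hence $\Phi$ gives a bijective morphism from the disjoint union of
the varieties on the right onto the fixed locus.
\end{proof}

\begin{example}
Let $C=\left(\begin{smallmatrix}2&-1\\-4&2\end{smallmatrix}\right)$,
$D=\diag(4,1)$ and $\Omega=\{(1,2)\}$. Then $Q^u$ is the four subspace quiver.
The functor $\Phi$ sends four subspaces $V_0,\dots,V_3$ of a space $V'$ to the
single subspace $V_0\oplus V_1z\oplus V_2z^2\oplus V_3z^3$ of $V'[z]/(z^4)$.
\end{example}

\begin{remark}
Proposition \ref{hall} is the counterpart of the sum over lifts by which Hall
polynomials are constructed in \cite[Sect. 3]{RSZ}. For the use of gradings and
coverings to compute Euler characteristics of quiver Grassmannians, see also
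Haupt \cite{Ha}.
\end{remark}

\section{Lie algebras associated to locally free modules}

We now show that the modules $\Phi(V)$ suffice to separate the elements of
$U(\n)$. The next lemma is the usual folding of Kac--Moody Lie algebras.

\begin{lemma}\label{folding}
There is an injective homomorphism $\iota:U(\n(C))\to U(\n(C^u))$ with
$\iota(e_i)=\sum_be_{(i,b)}$.
\end{lemma}

\begin{proof}
Let $\bar e_i,\bar f_i,\bar h_i\in\mathfrak{g}'(C^u)$ be the sums over $b$ of the
Chevalley generators at the vertices $(i,b)$. The $\bar h_i$ commute, and by
\eqref{fold},
$$[\bar e_i,\bar f_j]=\delta_{ij}\bar h_i,\qquad
[\bar h_i,\bar e_j]=c_{ij}\bar e_j,\qquad[\bar h_i,\bar f_j]=-c_{ij}\bar f_j.$$
The operators $\ad\bar e_i$ and $\ad\bar f_i$ are sums of commuting locally
nilpotent operators, so they are locally nilpotent. The Serre relations for $C$
now follow from the representation theory of $\mathfrak{sl}_2$. By the
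Gabber--Kac theorem we get a homomorphism
$\mathfrak{g}'(C)\to\mathfrak{g}'(C^u)$. It preserves the grading by height.

Suppose that its kernel meets $\n(C)$, and take a nonzero homogeneous element $x$
of minimal height in the intersection. The $\bar e_i$ are linearly independent,
so this height is at least $2$. By minimality $[f_i,x]=0$ for all $i$. Then $x=0$
by \cite[Lem. 1.5]{K}, a contradiction. So $\n(C)\to\n(C^u)$ is injective, and
the lemma follows from the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

\begin{theorem}\label{thmA}
The map $\eta_H:U(\n)\to\cM(H)$ is an isomorphism. In particular, the Lie algebra
generated by the $\theta_i$ is isomorphic to $\n$.
\end{theorem}

\begin{proof}
Let $\eta^u:U(\n(C^u))\to\cM(\C Q^u)$ be the isomorphism of Theorem
\ref{known1}(2). Proposition \ref{hall} says that
$$\eta_H(x)(\Phi(V))=\eta^u(\iota(x))(V)$$
for $x=e_{\bi}$, and hence for all $x\in U(\n)$. If $\eta_H(x)=0$, it follows
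that $\iota(x)=0$, and so $x=0$ by Lemma \ref{folding}.
\end{proof}

\begin{corollary}
The map $U(\n)\to\widetilde{\cM}(\Pi)/\mathcal{I}$, $e_i\mapsto\tth_i$, is an
isomorphism.
\end{corollary}

\begin{proof}
It is surjective by definition. Restriction of functions to $H$-modules is a
homomorphism $\widetilde{\cM}(\Pi)\to\cM(H)$, which kills $\mathcal{I}$ by
Theorem \ref{known1}(1). The composite
$U(\n)\to\widetilde{\cM}(\Pi)/\mathcal{I}\to\cM(H)$ is $\eta_H$, which is
injective.
\end{proof}

This completes the proof of Theorem A.

\section{A counterexample to the support conjecture}

In this section
$$C=\begin{pmatrix}2&-1&0&0\\-1&2&-1&0\\0&-2&2&-1\\0&0&-1&2\end{pmatrix},\qquad
D=\diag(2,2,1,1),\qquad\br=(2,3,4,2).$$
Thus $d(\br)=12+24+8=44$. Put $B=\C[\eps]/(\eps^2)$ and
$$M_1=Bx\oplus By,\qquad M_2=Bu_1\oplus Bu_2\oplus Bu_3,\qquad
M_3=\C^4,\qquad M_4=\C^2.$$
Relation \eqref{r2} says that $a_{12}$ and $a_{21}$ are $B$-linear, and imposes
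nothing on the other arrows. Consider the module structures in which
\begin{equation}\label{model}
a_{21}(x)=u_1,\quad a_{21}(y)=0,\quad a_{12}(u_1)=a_{12}(u_2)=0,\quad
a_{12}(u_3)=y,
\end{equation}
the maps $a_{32}$ and $a_{43}$ are zero, and the linear maps $a_{23}:M_3\to M_2$
and $a_{34}:M_4\to M_3$ are arbitrary. Every term of \eqref{r3} vanishes. Adding
$By$, $M_2$, $Bx$, $M_3$, $M_4$ in this order gives a chain of submodules which
can be refined to a flag. So these modules lie in $\Pi(\br)$. Let $Z$ be the
closure in $\Pi(\br)$ of the union of their $GL_2(B)\times GL_3(B)$-orbits.

\begin{lemma}
$Z$ is a maximal component of $\Pi(\br)$.
\end{lemma}

\begin{proof}
A pair $(a_{21},a_{12})$ in the orbit of \eqref{model} is given by a free summand
of rank one in $M_1$, a full flag of free summands in $M_2$, and two isomorphisms
between free modules of rank one. So this orbit has dimension $2(1+3+2)=12$. The
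maps $a_{23}$ and $a_{34}$ contribute $24$ and $8$. Thus $Z$ is irreducible of
dimension $44$, and Theorem \ref{known2}(1) applies.
\end{proof}

Put
$$T=\im a_{21}=Bu_1,\qquad P=\Ker a_{12}=Bu_1\oplus Bu_2.$$
For a generic module $M$ as above, $a_{23}$ and $a_{34}$ are injective. We then
identify $M_4$ and $M_3$ with complex subspaces $W\subset V$ of dimensions $2$
and $4$ in the $6$-dimensional space $M_2$. Generically we also have
\begin{equation}\label{generic}
V\cap T=V\cap\eps P=0,\qquad W\cap P=W\cap(T+\eps M_2)=0,
\end{equation}
since in each case the two dimensions add up to $6$.

By \eqref{generic}, the map $V\cap P\to P/\eps P$ is bijective. Let $v$ be the
preimage of the class of $u_1$. Likewise $W\to M_2/(T+\eps M_2)$ is bijective.
Let $w$ be the preimage of the class of $u_2$. Then
\begin{equation}\label{vw}
Bv=B(u_1+\lambda\eps u_2),\qquad T+Bw=T+B(u_2+\mu\eps u_3)
\end{equation}
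for scalars $\lambda,\mu$. Both are nonzero, because $v\notin T$ and $w\notin P$.

\begin{proposition}\label{flags}
Let $M$ satisfy the conditions above. For a word $\mathbf{j}$ of length three,
put $\bi(\mathbf{j})=(2,3,\mathbf{j},3,4,2,3,3,4)$. Then
$$\Fl_{\bi(1,1,2)}(M)=\Fl_{\bi(2,1,1)}(M)=\emptyset,\qquad
\chi(\Fl_{\bi(1,2,1)}(M))=2.$$
\end{proposition}

\begin{proof}
Take a flag $(M^k)$ of one of the three types. Let $L'\subset L''$ be its terms
of ranks one and two at the vertex $2$. Since $M^1$ vanishes at the vertex $1$
and $M^5$ contains $M_1$, we have
$$L'\subset P,\qquad T\subset L''.$$
Since $M^2$ and $M^7$ are submodules, $L'\cap V\neq0$ and $L''\cap W\neq0$. By
\eqref{generic}, it follows that
\begin{equation}\label{neq}
L'\neq T,\qquad L''\neq P.
\end{equation}
If $\mathbf{j}=(1,1,2)$, the submodule $M^4$ forces $T\subseteq L'$. If
$\mathbf{j}=(2,1,1)$, the submodule $M^3$ forces $L''\subseteq P$. Both
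contradict \eqref{neq}.

Let $\mathbf{j}=(1,2,1)$. We have $L'+T\subseteq L''\cap P$. If $L'$ and $T$ were
different modulo $\eps$, then $L'+T=P$, and so $L''=P$. If $L''$ and $P$ were
different modulo $\eps$, then $L''\cap P$ would be free of rank one, and so
$L'=T$. Hence $L'\equiv T$ and $L''\equiv P$ modulo $\eps$. By the definition of
$v$ and $w$, this gives $L'\cap V=\C v$ and $L''\cap W=\C w$. Therefore
$$L'=Bv,\qquad L''=T+Bw.$$
The first two terms at the vertex $3$ must be $\C v$ and $\C v+\C w$, and the
first term at the vertex $4$ must be $\C w$. The term $\ell$ of rank one at the
vertex $1$ contains $a_{12}(L'')=\C\eps y$. So $\ell=B(y+s\eps x)$ for some
$s\in\C$.

Conversely, these choices do occur. By \eqref{vw} we have $L'\subset L''$, since
\begin{equation}\label{accident}
u_1+\lambda\eps u_2=u_1+\lambda\eps(u_2+\mu\eps u_3).
\end{equation}
Also $a_{21}(\ell)\subseteq\eps T\subset L'$ for every $s$. Hence
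\begin{align*}
(0,L',0,0)&\subset(0,L',\C v,0)\subset(\ell,L',\C v,0)\subset(\ell,L'',\C v,0)\\
&\subset(M_1,L'',\C v,0)\subset(M_1,L'',\C v+\C w,0)\\
&\subset(M_1,L'',\C v+\C w,\C w)\subset(M_1,M_2,\C v+\C w,\C w)
\end{align*}
is a chain of submodules with the required factors. To complete it, one chooses
an arbitrary $3$-dimensional space between $\C v+\C w$ and $V$. So the flags are
parametrized by $\mathbb{A}^1\times\mathbb{P}^1$.
\end{proof}

\begin{theorem}
The function
$$f=\tth_2\tth_3\,\bigl(\tth_1^2\tth_2-2\tth_1\tth_2\tth_1+\tth_2\tth_1^2\bigr)\,
\tth_3\tth_4\tth_2\tth_3^2\tth_4$$
belongs to $\mathcal{I}$, and $\rho_Z(f)=-4$.
\end{theorem}

\begin{proof}
The middle factor is $(\ad\tth_1)^2(\tth_2)$. The value follows from Proposition
\ref{flags}.
\end{proof}

This proves Theorem B.

\begin{remark}
The flags above exist because the term $\lambda\mu\eps^2u_3$ in \eqref{accident}
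is zero. In the next two sections we show that, in a fixed degree, such
coincidences have no effect on generic Hall numbers when the order of truncation
is large.
\end{remark}

\section{Semicanonical bases in symmetrizable type}

\subsection{Lattices}
We return to arbitrary $C$ and $D$, and write $\Pi_n=\Pi(C,nD)$. Following the
treatment of $H$ in \cite{GLSr}, we view all $\Pi_n$ as quotients of one algebra
over $R=\C[[t]]$. Let $\widehat{\Pi}$ be the $R$-algebra with the same quiver as
$\Pi$, with the relations \eqref{r2} and \eqref{r3}, and with $\eps_i^{c_i}=t$ at
the vertex $i$ in place of \eqref{r1}. By \eqref{r2}, the element
$\sum_i\eps_i^{c_i}$ is central in $\Pi_n$. Hence
$$\widehat{\Pi}/t^n\widehat{\Pi}=\Pi_n.$$

Put $R_i=R[\eps_i]/(\eps_i^{c_i}-t)=\C[[\eps_i]]$. For a commutative $R$-algebra
$S$, a \emph{family over $S$} is a $\widehat{\Pi}\otimes_RS$-module $M$ such that
each $M_i$ is projective of a constant finite rank $r_i$ over $R_i\otimes_RS$. A
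\emph{lattice} is a family over $R$. The families over $R/t^n$ are the locally
free $\Pi_n$-modules.

We need the description of the relations given in \cite{GLS1}. Identify the
subrings $\C[[\eps_i^{f_{ji}}]]\subseteq R_i$ and
$\C[[\eps_j^{f_{ij}}]]\subseteq R_j$, and call this ring $R_{ij}$. Then
\eqref{r2} says that the arrows are $R_{ij}$-linear. For a family $M$ put
$$\widetilde{M}_i=\bigoplus_{j,g}R_i\otimes_{R_{ij}}M_j.$$
This module is projective of rank $\sum_{j\neq i}|c_{ij}|r_j$ over
$R_i\otimes_RS$. Giving the arrows which end or start in $i$ is equivalent to
giving the $R_i\otimes_RS$-linear maps
\begin{align*}
\inn_i&:\widetilde{M}_i\to M_i,&r\otimes m&\mapsto\sgn(i,j)\,r\,a_{ij}^{(g)}m,\\
\out_i&:M_i\to\widetilde{M}_i,&m&\mapsto\Bigl(\sum_{f=0}^{f_{ji}-1}
\eps_i^f\otimes a_{ji}^{(g)}\eps_i^{f_{ji}-1-f}m\Bigr)_{j,g}.
\end{align*}
Relation \eqref{r3} becomes $\inn_i\circ\out_i=0$, and $\fac_iM$ is the cokernel
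of $\inn_i$.

The main step is the following claim, whose proof occupies Section 7.

\begin{claim}\label{claim}
Let $M$ be a lattice of rank vector $\br$. For each word $\bi$, the integer
$\chi(\Fl_{\bi}(M/t^nM))$ is independent of $n$ for large $n$. There is a linear
form $\delta_M$ on $U(\n)_{\br}$ which sends each $e_{\bi}$ of degree $\br$ to
this integer.
\end{claim}

\subsection{Lifting the maximal components}
Let $\bs=((i_1,p_1),\dots,(i_l,p_l))$ with $\sum_kp_k\alpha_{i_k}=\br$. In
$\bigoplus_i(R_i\otimes_RS)^{r_i}$, let $M^0=0$, and let $M^k$ be obtained from
$M^{k-1}$ by adding the next $p_k$ basis vectors at the vertex $i_k$. Let
$\cZ_{\bs}$ be the $R$-scheme whose $S$-points are the structures of a family on
this module such that, for all $k$, $M^k$ is a submodule and the map $\inn_{i_k}$
of $M^{k-1}$ is surjective. We call $\bs$ \emph{admissible} if the special fibre
of $\cZ_{\bs}$ is nonempty.

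\begin{lemma}\label{tower}
Let $\bs$ be admissible. Then $\cZ_{\bs}$ is smooth over $R$, and each variety
$\cZ_{\bs}(R/t^n)$ is irreducible. Moreover, $\cZ_{\bs}$ has an open subscheme
with nonempty special fibre which is isomorphic to an open subscheme of an affine
space over $R$.
\end{lemma}

\begin{proof}
Put $(i,p)=(i_l,p_l)$, and let $\bs'$ be obtained by deleting this last pair. The
modules $M^{l-1}$ and $M^l$ have the same $\widetilde{M}_i$. To extend a
structure from $M^{l-1}$ to $M^l$, we only have to define $\out_i$ on the $p$ new
basis vectors. The relation at $i$ says that the values lie in $\Ker\inn_i$. The
other relations are not affected, because the arrows ending in $i$ take their
values in $M^{l-1}$.

Surjectivity of $\inn_i$ is an open condition on $\cZ_{\bs'}$. Where it holds,
$\Ker\inn_i$ is projective and commutes with base change. Thus $\cZ_{\bs}$ is a
vector bundle over an open subscheme of $\cZ_{\bs'}$, of rank
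\begin{equation}\label{rank}
c_i\,p\,(\tilde r-r'),\qquad\text{where}\quad
\tilde r=\sum_{j\neq i}|c_{ij}|r_j,\quad r'=r_i-p.
\end{equation}
By induction, $\cZ_{\bs}$ is smooth, its special fibre is irreducible, and it has
an open subscheme as stated. By smoothness, $\cZ_{\bs}(R/t^n)$ is an iterated
affine bundle over the special fibre.
\end{proof}

Let $Z_{\bs,n}$ be the closure in $\Pi_n(\br)$ of the set of modules having a
regular filtration of type $\bs$. This set is the union of the orbits of
$\prod_iGL_{r_i}(R_i/t^n)$ through $\cZ_{\bs}(R/t^n)$. It is empty unless $\bs$
is admissible.

\begin{lemma}\label{components}
For every $n\geq1$, the maximal components of $\Pi_n(\br)$ are exactly the sets
$Z_{\bs,n}$ with $\bs$ admissible.
\end{lemma}

\begin{proof}
Let $\bs$ be admissible. Then $Z_{\bs,n}$ is irreducible by Lemma \ref{tower}. A
module has at most one regular filtration of type $\bs$, since $M^{k-1}$ is the
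kernel of $M^k\to\fac_{i_k}M^k$. So $\dim Z_{\bs,n}$ is the sum of
$\dim\cZ_{\bs}(R/t^n)$ and the dimension of the variety of chains of free
summands of the prescribed ranks. In the notation of \eqref{rank}, the last pair
of $\bs$ contributes
$$nc_ip(\tilde r-r')+nc_ipr'=nc_ip\tilde r=n\,d(\br)-n\,d(\br-p\alpha_i).$$
By induction $\dim Z_{\bs,n}=n\,d(\br)$, which is the maximal dimension for the
symmetrizer $nD$.

Conversely, there are only finitely many $\bs$ of degree $\br$. By Theorem
\ref{known2}(2), each maximal component is therefore contained in some
$Z_{\bs,n}$, and hence equal to it.
\end{proof}

\begin{lemma}\label{general}
For each admissible $\bs$ there is a lattice $M_{\bs}\in\cZ_{\bs}(R)$ such that
$$\rho_{Z_{\bs,n}}(\tth_{\bi})=\chi(\Fl_{\bi}(M_{\bs}/t^nM_{\bs}))$$
for all $n\geq1$ and all words $\bi$. Its reduction modulo $t$ can be chosen in
any given dense open subset of the special fibre.
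\end{lemma}

\begin{proof}
There are finitely many words of degree $\br$. So $\cZ_{\bs}(R/t^n)$ has a dense
open subset $O_n$ on which all $\tth_{\bi}$ are constant. The orbits through
$O_n$ are dense in $Z_{\bs,n}$, so the constants are the generic values. We
shrink $O_1$ to lie in the given open subset.

Use the open subscheme of affine space from Lemma \ref{tower}. An $R$-point of
the affine space is a tuple of power series. Its reduction modulo $t^n$ lies in
$O_n$ as soon as a certain nonzero polynomial $F_n$ in its coefficients does not
vanish. All $F_n$ are defined over one countable subfield of $\C$. It suffices to
choose the coefficients of the power series algebraically independent over this
subfield.
\end{proof}

\subsection{The basis}

\begin{proof}[Proof of Theorem C]
Apply Claim \ref{claim} to the finitely many lattices $M_{\bs}$ of rank vector
$\br$. By Lemma \ref{general}, there is an $n_0$ such that
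\begin{equation}\label{stable}
\rho_{Z_{\bs,n}}(\tth_{\bi})=\delta_{M_{\bs}}(e_{\bi})
\end{equation}
for all $n\geq n_0$, all admissible $\bs$ and all words $\bi$ of degree $\br$.
Fix $n\geq n_0$.

(1) The Serre relations hold in $U(\n)$. So \eqref{stable} shows that
$\rho_{Z_{\bs,n}}$ vanishes on $\mathcal{I}$. By Lemma \ref{components}, this
covers all maximal components.

(2) By Theorem \ref{known2}(4), the resulting forms $\rho_Z$ on $U(\n)_{\br}$ are
linearly independent. By Theorem \ref{known2}(3), there are $\dim U(\n)_{\br}$ of
them. So they form a basis. As a set, this basis is
$\{\delta_{M_{\bs}}\mid\bs\text{ admissible}\}$, which does not involve $n$.

Let $\{f_Z\}$ be the dual basis. If $\varphi_i(Z)<p$, a generic module in $Z$ has
no quotient $E_i^p$, so $\rho_Z$ vanishes on $U(\n)e_i^p$. Hence the degree $\br$
part of $U(\n)e_i^p$ lies in the span of the $f_Z$ with $\varphi_i(Z)\geq p$.
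Both spaces have dimension $\dim U(\n)_{\br-p\alpha_i}$: the first because
$U(\n)$ is a domain, the second by Theorem \ref{known2}(3). So they are equal.
\end{proof}

\begin{corollary}
Let $L$ be an irreducible integrable lowest weight module with lowest weight
vector $v$. The nonzero vectors $fv$, $f\in\mathcal{S}$, form a basis of $L$.
\end{corollary}

\begin{proof}
By \cite[Cor. 10.4]{K}, the kernel of $U(\n)\to L$ is a sum of left ideals
$U(\n)e_i^{p_i}$. So it is spanned by a subset of $\mathcal{S}$.
\end{proof}

\section{Proof of Claim \ref{claim}}

Let $K=\C((t))$, and let $K_i$ be the field of fractions of $R_i$. We proceed in
two steps. First we identify the limit of the Hall numbers with an invariant of
the flag variety over $K$. Then we check the Serre relations for this invariant,
using the fact that the $K_i$ are fields.

By a \emph{weak N\'eron model} we mean a smooth separated $R$-scheme $Y$ of
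finite type such that $Y_K$ is proper and $Y(R)=Y(K)$. We write $Y_0$ for its
special fibre. Taking the Euler characteristic of the motivic Serre invariant of
Loeser and Sebag \cite{LS}, as extended by Nicaise, gives the following.

\begin{theorem}[{\cite[Sect. 5]{N}}]\label{serre}
There is a ring homomorphism $\sigma$ from the Grothendieck ring of $K$-varieties
to $\Z$ such that $\sigma(Y_K)=\chi(Y_0)$ for every weak N\'eron model $Y$.
\end{theorem}

We note that
\begin{equation}\label{nopoints}
\sigma(U)=0\qquad\text{if }U(K)=\emptyset.
\end{equation}
Indeed, by additivity we may assume that $U$ is smooth and connected. Choose a
smooth compactification whose boundary has simple normal crossings. It has no
$K$-points, for otherwise they would be Zariski dense by the implicit function
theorem. So the compactification and all intersections of boundary components are
weak N\'eron models with empty special fibre. Now use inclusion and exclusion.

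The next lemma is a variant of a computation of Denef and Loeser \cite{DL}.

\begin{lemma}\label{tube}
Let $Y$ be an irreducible weak N\'eron model and $X\subseteq Y$ a closed
subscheme. Then $\chi(X(R/t^n))=\sigma(X_K)$ for all large $n$.
\end{lemma}

\begin{proof}
The variety $Y(R/t^n)$ is an iterated affine bundle over $Y_0$. So the formula
holds for $X=Y$ and all $n\geq1$. Assume that the ideal $\mathcal{J}$ of $X$ is
nonzero, and put $U=Y_K\setminus X_K$. Let
$$A_n=\{y\in Y(R)\mid\operatorname{ord}_t\mathcal{J}(y)<n\}.$$
This is a cylinder, that is, the preimage of a constructible subset of some
$Y(R/t^m)$. The Euler characteristic of that subset does not depend on $m$, and
we denote it by $\chi(A_n)$. We have to show that $\chi(A_n)=\sigma(U)$ for large
$n$.

By resolution of singularities \cite{Hi}, there is a proper birational morphism
$h:\overline{Y}\to Y$, which is an isomorphism over $U$, such that $\overline{Y}$
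is regular and $t\mathcal{J}\mathcal{O}_{\overline{Y}}$ defines a divisor with
simple normal crossings. Let $Y'\subseteq\overline{Y}$ be the locus which is
smooth over $R$. Every $R$-point of $\overline{Y}$ lies in $Y'$
\cite[Sect. 3.1]{BLR}. Since $h$ is proper, $Y'$ is a weak N\'eron model.

Let $\Delta_1,\dots,\Delta_p$ be the components of the divisor which dominate
$\operatorname{Spec}R$. Their intersections, restricted to $Y'$, are smooth over
$R$. So they are weak N\'eron models too. Inclusion and exclusion gives
\begin{equation}\label{acampo}
\sigma(U)=\chi\bigl(Y'_0\setminus(\Delta_1\cup\cdots\cup\Delta_p)\bigr).
\end{equation}

The map $h$ induces a bijection from the cylinder
$A'_n=h^{-1}(A_n)\subseteq Y'(R)$ to $A_n$. The Jacobian of $h$ vanishes only
where $t\mathcal{J}$ does, so its order is bounded on $A'_n$. Let $A'_{n,e}$ be
the part of $A'_n$ on which this order is $e$. By the change of variables theorem
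\cite{Se}, for large $m$ the map $h$ between the images of $A'_{n,e}$ and
$h(A'_{n,e})$ modulo $t^m$ is a piecewise trivial fibration with fibre
$\mathbb{A}^e$, and $h(A'_{n,e})$ is a cylinder. Summing over the finitely many
$e$, we obtain $\chi(A_n)=\chi(A'_n)$.

We compute $\chi(A'_n)$ by projecting to $Y'_0$. At a closed point $y\in Y'_0$
there are formal coordinates $x_1,\dots,x_d$ over $R$ in which
$\mathcal{J}\mathcal{O}_{Y'}$ is generated by
\begin{equation}\label{monomial}
t^{N}x_1^{N_1}\cdots x_q^{N_q},\qquad N_1,\dots,N_q>0.
\end{equation}
Here $q$ is the number of $\Delta_k$ through $y$, and $N$ takes only finitely
many values as $y$ varies. Let $n$ exceed all of them. If $q=0$, every $R$-point
through $y$ lies in $A'_n$, so the fibre over $y$ has Euler characteristic $1$.
If $q>0$, the fibre is stable under scaling $x_1$ by $\C^*$. There are no fixed
points, because $x_1\not\equiv0$ modulo $t^n$ on $A'_n$. So this fibre has Euler
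characteristic $0$. Thus $\chi(A'_n)$ is the right side of \eqref{acampo}.
\end{proof}

Now let $M$ be a lattice of rank vector $\br$. Let $Y$ be the product over $i$ of
the Weil restrictions from $R_i$ to $R$ of the full flag schemes of the $M_i$. It
is smooth and irreducible. Its generic fibre is projective because $K_i/K$ is
separable, and $Y(R)=Y(K)$ because flag schemes are proper. So $Y$ is a weak
N\'eron model.

A word $\bi$ of degree $\br$ prescribes how to merge the flags at the different
vertices into a single chain. Let $X_{\bi}\subseteq Y$ be the closed subscheme on
which the terms of this chain are stable under the arrows. Then
$X_{\bi}(R/t^n)=\Fl_{\bi}(M/t^nM)$. By Lemma \ref{tube},
\begin{equation}\label{limit}
\chi(\Fl_{\bi}(M/t^nM))=\sigma(X_{\bi,K})\qquad\text{for large }n.
\end{equation}
The second step adapts Lusztig's proof of the Serre relations
\cite[Sect. 12]{L91}.

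\begin{lemma}\label{relation}
Let $i\neq j$ and $m=1-c_{ij}$. Let $\mathbf{a},\mathbf{b}$ be words such that
the words $\bi(p)=(\mathbf{a},i^p,j,i^{m-p},\mathbf{b})$ have degree $\br$. Then
$$\sum_{p=0}^m(-1)^p\binom{m}{p}\sigma(X_{\bi(p),K})=0.$$
\end{lemma}

\begin{proof}
Let $P$ be the $K$-variety of chains of subfamilies of $M\otimes_RK$ which have
first the steps prescribed by $\mathbf{a}$, then one step of rank vector
$m\alpha_i+\alpha_j$, and then the steps prescribed by $\mathbf{b}$. Each
$X_{\bi(p),K}$ maps to $P$. Let $N$ be the family on $P$ given by the
subquotient at the middle step. Then $N_i$ has rank $m$ and $\widetilde{N}_i$ has
rank $m-1$. Refining a point of $P$ to a point of $X_{\bi(p),K}$ amounts to
choosing a full flag of $N_i$ whose term $L$ of rank $p$ satisfies
\begin{equation}\label{between}
\im\inn_i\subseteq L\subseteq\Ker\out_i.
\end{equation}

Let $P_{a,b}\subseteq P$ be the reduced locally closed subvariety of points $x$
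at which $\out_i\circ\inn_i=0$, and such that $\inn_i$ and $\out_i$ have ranks
$a$ and $b$ at every point of $P\otimes_KK_i$ above $x$. Since $K_i$ is a field,
there is only one point above a $K$-point. So by \eqref{between}, every $K$-point
of $X_{\bi(p),K}$ lies over some $P_{a,b}$. By \eqref{nopoints}, the part of
$X_{\bi(p),K}$ lying over the complement of the $P_{a,b}$ contributes zero.

On $P_{a,b}$, the modules $\im\inn_i\subseteq\Ker\out_i\subseteq N_i$ form a
chain of direct summands of constant ranks $a$, $m-b$ and $m$. This chain is
trivial Zariski locally on $P_{a,b}$, because projective modules of constant rank
over a semilocal ring are free. So over $P_{a,b}$ the variety $X_{\bi(p),K}$ is a
Zariski locally trivial fibration. Its fibre is the Weil restriction to $K$ of
$F\otimes_{\C}K_i$, where $F$ is the variety of full flags in $\C^m$ whose $p$-th
term lies between $\C^a$ and $\C^{m-b}$.

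The variety $F$ is smooth and projective. Thus the Weil restriction of
$F\otimes_{\C}R_i$ is a weak N\'eron model, and its special fibre $F(H_i)$ is an
iterated affine bundle over $F$. Hence the value of $\sigma$ on our fibre is
$$\chi(F)=p!\,(m-p)!\binom{m-a-b}{p-a}.$$
The sum in the statement is therefore equal to
$$m!\sum_{a,b}\sigma(P_{a,b})\sum_{p}(-1)^p\binom{m-a-b}{p-a}.$$
If $P_{a,b}\neq\emptyset$, the relation $\inn_i\circ\out_i=0$ shows that $a+b$ is
at most the rank $m-1$ of $\widetilde{N}_i$. So $m-a-b\geq1$, and the inner sum
vanishes.
\end{proof}

By Lemma \ref{relation}, the assignment $\bi\mapsto\sigma(X_{\bi,K})$ vanishes on
the degree $\br$ part of the ideal of Serre relations in the free algebra.
Together with \eqref{limit}, this proves Claim \ref{claim}. The proof of Theorem
C is now complete.

\begin{proof}[Proof of Theorem D]
If $D$ is the identity matrix, then $R_i=R$, and all our schemes are obtained by
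base change from $\C$. Fix an admissible $\bs$ and a word $\bi$, and write $Z_0$
for the special fibre of $\cZ_{\bs}$. The schemes $X_{\bi}$ of the lattices in
$\cZ_{\bs}(R)$ are the pullbacks of one closed subscheme
$\mathcal{X}\subseteq Z_0\times Y_0$. If $\mathcal{X}=Z_0\times Y_0$, then
\eqref{limit} holds for all $n\geq1$.

Otherwise, take a log resolution of the ideal of $\mathcal{X}$ which is an
isomorphism outside $\mathcal{X}$. By generic smoothness, there is a dense open
subset of $Z_0$ over which the resolution and all intersections of components of
the divisor are smooth. By Lemma \ref{general}, we may assume that
$M_{\bs}/tM_{\bs}$ lies in this subset for each of the finitely many $\bi$.

Pulling back along $M_{\bs}:\operatorname{Spec}R\to Z_0$, we obtain a morphism
$h$ as in the proof of Lemma \ref{tube}, with $N=0$ in \eqref{monomial} at every
point. That proof then gives \eqref{limit} for all $n\geq1$. Hence \eqref{stable}
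holds for all $n\geq1$. For $n=1$, the forms $\rho_Z$ are the generic values on
the components of Lusztig's nilpotent varieties, and their dual basis is by
definition the semicanonical basis of \cite{L00}.
\end{proof}

\begin{remark}
For non-symmetric $C$, Theorem B shows that $n_0=1$ is impossible in general. Our
proof gives no explicit value of $n_0$, and we do not know whether it can be
chosen independently of $\br$.
\end{remark}

\end{document}
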